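\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,cite}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ds}{\mathsf{d}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}

\title[Schauder theory at linear growth]{Sharp Schauder theory at linear growth}
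\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Scalar $BV$-minimizers of variational integrals such as
\[
w\mapsto\int_\Omega \mathfrak c(x)f(Dw)\dd x,\qquad 1\le \mathfrak c(\cdot)\in C^{\alpha},\quad 0<\alpha<2,
\]
where $f\in C^2$ is $\mu$-elliptic and grows linearly, have locally H\"older continuous gradient whenever $1<\mu\le 1+\alpha$. For $\mu>1+\alpha$ they can jump. For multi-phase integrals with growth powers $q_i$ and $C^{0,\alpha_i}$ coefficients, the exact condition for the Lipschitz continuity of bounded minimizers is $q_i\le 2-\mu+\alpha_i$.
\end{abstract}

\maketitle

\section{Introduction}
In this paper we determine when Schauder theory holds for $\mu$-elliptic variational integrals at linear growth. We consider
\begin{equation}\label{functional}
w\mapsto \F(w,\Omega)\coloneqq\int_\Omega F(x,Dw)\dd x,
\end{equation}
where $\Omega\subset\R^n$, $n\ge2$, is open, $w$ is scalar, and $\F$ is extended to $BV$ in the usual way, see \eqref{bv}. Throughout, $F$ and $\partial F\equiv\partial_zF$ are continuous on $\Omega\times\R^n$, and $F(x,\cdot)\in C^2(\R^n\setminus\{0\})$. Linear growth and $\mu$-ellipticity mean that, for some $L\ge1$, $\mu>1$ and all $z\neq0$,
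\begin{equation}\label{lin}
\frac{|z|}{L}-L\le F(x,z)\le L(1+|z|),\qquad
\frac{|\xi|^2}{L(1+|z|)^{\mu}}\le\partial^2F(x,z)\xi\cdot\xi\le\frac{L|\xi|^2}{|z|}.
\end{equation}
On the dependence on $x$ we assume that, for some $\alpha\in(0,2)$,
\begin{equation}\label{coef}
\|\partial F(\cdot,z)\|_{C^\alpha(\Omega)}\le L\qquad\text{for all }z\in\R^n,
\end{equation}
where $C^\alpha=C^{0,\alpha}$ if $\alpha\le1$ and $C^\alpha=C^{1,\alpha-1}$ if $\alpha>1$. Only when $\mu>2$, we also require that, in the sense of quadratic forms,
\begin{equation}\label{hess}
\partial^2F(x,z)\le(1+L|x-y|)\,\partial^2F(y,z).
\end{equation}
The basic model is $F(x,z)=\mathfrak c(x)f(z)$ with $1\le\mathfrak c(\cdot)\in C^\alpha(\Omega)$; it satisfies \eqref{hess} as soon as $\mathfrak c(\cdot)$ is Lipschitz. Typical choices of $f$ are
\begin{equation}\label{fmu}
f_\mu(z)\coloneqq\int_0^{|z|}\bigl(1-(1+s)^{1-\mu}\bigr)\dd s
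\end{equation}
and $(1+|z|^m)^{1/m}$ with $1<m\le2$, for which $\mu=1+m$. In these examples the ellipticity ratio grows like $|z|^{\mu-1}$, and a function with finite energy can be discontinuous across a hypersurface. Our main result is the following.

\begin{thm}\label{t1}
Assume \eqref{lin} and \eqref{coef}, and also \eqref{hess} if $\mu>2$. If
\begin{equation}\label{sharp}
1<\mu\le1+\alpha,
\end{equation}
then every local minimizer $u\in BV_{\loc}(\Omega)$ of $\F$ is locally Lipschitz continuous, and on every ball $B_r\Subset\Omega$ with $r\le1$ it satisfies
\begin{equation}\label{est}
\|Du\|_{L^\infty(B_{r/2})}\le\frac{c}{r^{\theta}}\exp\Bigl(c\osc_{B_r}u\Bigr),
\end{equation}
with $c\equiv c(n,\mu,L)$ and $\theta\equiv\theta(\mu)$. If in addition $\partial^2F$ is continuous on $\Omega\times\R^n$, then $Du$ is locally H\"older continuous, and $Du\in C^{0,\alpha}_{\loc}(\Omega)$ when $\alpha<1$.
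\end{thm}

The proof also covers integrands whose growth changes from point to point, such as the multi-phase energy
\begin{equation}\label{multi}
w\mapsto\int_\Omega\Bigl[1+f_\mu(Dw)+\sum_{i=1}^k a_i(x)|Dw|^{q_i}\Bigr]\dd x,\qquad 0\le a_i(\cdot)\in C^{0,\alpha_i}(\Omega),\quad q_i>1,
\end{equation}
which has linear growth where all the coefficients vanish. We write $\br z\coloneqq1+|z|$.

\begin{thm}\label{t2}
Let $\mu>1$, $\alpha_i\in(0,1]$, $q_i\ge1$ for $i\in\{1,\dots,k\}$, and $q\coloneqq\max_iq_i$. Assume that
\begin{equation}\label{gen}
\begin{cases}
\ L^{-1}\br z\le F(x,z)\le L\br z^{q},\\
\ \br z|\partial F(x,z)|+|z|^2|\partial^2F(x,z)|\le LF(x,z),\\
\ \partial^2F(x,z)\xi\cdot\xi\ge L^{-1}\br z^{-\mu}|\xi|^2,
\end{cases}
\end{equation}
that $|\partial F(x,z)-\partial F(y,z)|\le L\sum_i|x-y|^{\alpha_i}\br z^{q_i-1}$, and that
\begin{equation}\label{sharp2}
q_i\le2-\mu+\alpha_i\qquad\text{for all }i\in\{1,\dots,k\}.
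\end{equation}
Then every locally bounded local minimizer $u\in BV_{\loc}(\Omega)$ of $\F$ is locally Lipschitz continuous and satisfies \eqref{est}, with $c\equiv c(n,\mu,L,k)$. If $\partial^2F$ is continuous on $\Omega\times\R^n$, then $Du$ is locally H\"older continuous. When $q\le n/(n-1)$, every local minimizer is locally bounded.
\end{thm}

The bounds \eqref{sharp} and \eqref{sharp2} are optimal, and so is the exponential in \eqref{est}.

\begin{thm}\label{t3}
Let $\Omega=B_1(0)$, $\mu>1$ and $\alpha\in(0,2)$.
\begin{itemize}
\item[(i)] Let either $F=(1+|x_1|^\alpha)f_\mu(z)$ with $\mu>1+\alpha$, or $F=1+f_\mu(z)+|x_1|^\alpha|z|^q$ with $q>\max\{1,2-\mu+\alpha\}$. Then $\F$ has a bounded local minimizer that jumps across $\{x_1=0\}$.
\item[(ii)] Let $F=(1+|x_1|^\alpha)f_\mu(z)$ with $\mu=1+\alpha$. For every $\varepsilon\in(0,1/2)$ there is a local minimizer $u\in C^1(\Omega)$ with $|Du(0)|=\varepsilon^{-1}-1$ and $\osc_\Omega u\le c(\alpha)\log(1/\varepsilon)$.
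\end{itemize}
\end{thm}

We now compare these statements with earlier work. The interior gradient bound for the area integrand, for which $\mu=3$, is due to Bombieri \& De Giorgi \& Miranda \cite{BDM}. Ladyzhenskaya \& Ural'tseva \cite{LU} extended it to area-type problems with $C^2$ coefficients, and Giaquinta \& Modica \& Sou\v cek \cite{GMS} showed that slightly rougher coefficients can produce jumps. The examples in Theorem \ref{t3} use their one-dimensional mechanism; for related ones see \cite[Section 4.4]{Bi03} and \cite{FPS}. For autonomous integrands, Bildhauer \cite{Bi02,Bi03} proved the gradient H\"older continuity of bounded minimizers when $\mu<3$, see also Beck \& Schmidt \cite{BS13,BS15}, while C. De Filippis \cite{D26} found non-Lipschitz minimizers when $\mu>3$. The positive results just listed are obtained by differentiating the equation. For H\"older coefficients at linear growth, the closest result we know is that of Fu{\ss}angel \& Priyasad \& Stephan \cite{FPS}. They obtain higher integrability of the gradient and bounds on the singular set, for vector-valued minimizers and $\mu$ close to one.

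Nonuniformly elliptic Schauder theory was created by C. De Filippis \& Mingione \cite{DM1,DM3} for superlinear integrands, and they brought it to nearly linear growth in \cite{DM2}. F. De Filippis \& Piccinini \cite{DP}, whose paper is our starting point, then treated
\begin{equation}\label{log}
w\mapsto\int_\Omega\Bigl[|Dw|\log(1+|Dw|)+\sum_{i=1}^ka_i(x)|Dw|^{q_i}\Bigr]\dd x
\end{equation}
for $q_i<1+\alpha_i/n$. Bounded minimizers with $k=1$ and $q_1<1+\alpha_1$ are studied in \cite{DDP}, and general vectorial problems in \cite{DDH}. The results of \cite{DM2,DP,DDP,DDH} require superlinear growth and $\mu$ sufficiently close to one. In \cite[Section 1.1]{DDP} the inequality $q<2-\mu+\alpha$ is proposed as a formal threshold, and it is suggested that nearly linear growth is the limiting configuration for Schauder theory; see also \cite{D25,DDH}. Theorems \ref{t1}--\ref{t3} prove that this threshold is the true one, that equality is admissible, and that the theory does reach linear growth. The line $\mu=1+\alpha$ joins logarithmic growth, where every H\"older exponent is admissible, to the area integrand, where two derivatives are needed. Since \eqref{log} is $\mu$-elliptic for every $\mu>1$, Theorem \ref{t2} contains the Lipschitz regularity proved in \cite{DP}, and gives it for bounded minimizers whenever $q_i<1+\alpha_i$.

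Condition \eqref{sharp} has a simple meaning. A bounded function can keep a slope $M$ across a layer of width $1/M$. In this layer the coefficients change the flux $\partial F$ by $M^{-\alpha}$, whereas doubling the slope changes it by $M^{1-\mu}$. When $\mu=1+\alpha$ the two effects have the same size, so no power of the gradient can be lost. For this reason we do not compare with frozen problems. The proof has two parts.
\begin{itemize}
\item We first bound a double integral of difference quotients, which gives H\"older continuity with exponent close to one. The equation forces $Du(x)$ and $Du(y)$ to be close on the pairs $(x,y)$ that carry the integral, while a Hardy-type inequality forces them to be apart. An exponential weight makes the critical term small. This is an integral counterpart of the doubling of variables of Ishii \& Lions \cite{IL}. Exponential weights are classical in gradient bounds \cite{LU,Ko}, and powers of finite differences are used as test functions in \cite{BLS,DM3,DDP}.
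\item We then show that the largest difference quotient of $u$ barely increases when the step is halved. This yields the Lipschitz bound. As in \cite{DM3}, the first part leaves enough room to lose any fixed power of the gradient here.
\end{itemize}

\subsubsection*{Organization of the paper} Section \ref{pre} contains notation, structural inequalities and approximation lemmas. In Section \ref{apriori} we prove \eqref{est} for $C^1$ solutions. Theorems \ref{t1}--\ref{t3} are proved in Section \ref{main}.

\section{Preliminaries}\label{pre}
\subsection{Notation}
Balls $B_r$ are concentric unless their centers are displayed. The letter $c\ge1$ denotes a constant that may change from line to line, and that depends only on $n,\mu,L$ unless otherwise stated. We denote by $\varrho_\varepsilon$ a standard radial mollifier supported in $B_\varepsilon(0)$, and we set
\[
A\coloneqq\partial F,\qquad \V(x;z,z')\coloneqq(A(x,z)-A(x,z'))\cdot(z-z').
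\]
For $w\in BV_{\loc}(\Omega)$ we write $Dw=\nabla w\dd x+D^sw$. For Borel sets $U\Subset\Omega$ we define
\begin{equation}\label{bv}
\F(w,U)\coloneqq\int_UF(x,\nabla w)\dd x+\int_UF^\infty\Bigl(x,\frac{{\rm d}D^sw}{{\rm d}|D^sw|}\Bigr)\dd|D^sw|,
\end{equation}
where $F^\infty(x,z)\coloneqq\lim_{s\to\infty}F(x,sz)/s\in[0,\infty]$.

\begin{definition}
A function $u\in BV_{\loc}(\Omega)$ is a local minimizer of $\F$ if, for every open set $U\Subset\Omega$, we have $\F(u,U)<\infty$ and $\F(u,U)\le\F(w,U)$ for all $w\in BV_{\loc}(\Omega)$ with $\supp(u-w)\subset U$.
\end{definition}

For superlinear integrands this is the usual notion of local minimizer in $W^{1,1}_{\loc}$.

\subsection{Standing assumptions}\label{standing}
We prove Theorems \ref{t1} and \ref{t2} together. In both of them $1<\mu<3$, and we put
\[
\sigma\coloneqq\frac{3-\mu}{2}\in(0,1),\qquad \nu\coloneqq\min\{1,\mu-1\}.
\]
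The statements are local, so we may take $\Omega$ to be a ball of radius at most $2$. After adding a constant to $F$ and enlarging $L$, we may assume that \eqref{gen} holds with $q=1+\sigma$, and that we are in one of the following cases.
\begin{itemize}
\item[(A)] $\mu\le2$ and $|A(x,z)-A(y,z)|\le L\bigl(|x-y|^{\mu-1}+|x-y|\br z^{2-\mu}\bigr)$.
\item[(B)] $\mu>2$, \eqref{hess} holds, $|\partial_xA|\le L$ and $|\partial_xA(x,z)-\partial_xA(y,z)|\le L|x-y|^{\mu-2}$.
\end{itemize}
This is immediate for Theorem \ref{t1}. In Theorem \ref{t2} we have $1\le q_i\le3-\mu\le1+\sigma$, so $\mu\le2$. Moreover $0\le\alpha_i+1-\mu\le2-\mu$, so (A) follows from
\[
t^{\alpha_i}\br z^{q_i-1}\le t^{\mu-1}(t\br z)^{\alpha_i+1-\mu}\le t^{\mu-1}+t\br z^{2-\mu}.
\]
These assumptions are in force until the proof of Theorem \ref{t3}. In both cases
\begin{equation}\label{osc}
|A(x,z)-A(y,z)|\le c|x-y|^\nu(1+|x-y||z|).
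\end{equation}
Integrating the last line of \eqref{gen} along the segment from $z'$ to $z$, we also get
\begin{equation}\label{mon}
\V(x;z,z')\ge\frac{|z-z'|}{L}\int_0^{|z-z'|}(\br{z'}+s)^{-\mu}\dd s.
\end{equation}

\subsection{Other results}
We shall use two known lemmas. The first is \cite[Lemma 6.1]{Giu}; for the second see \cite{Li,Ma}.

\begin{lem}\label{iter}
Let $I\colon[r_1,r_2]\to[0,\infty)$ be bounded and let $a,b,\gamma\ge0$. If
$I(R_1)\le\frac12I(R_2)+a(R_2-R_1)^{-\gamma}+b$ whenever $r_1\le R_1<R_2\le r_2$, then $I(r_1)\le c(\gamma)[a(r_2-r_1)^{-\gamma}+b]$.
\end{lem}

\begin{lem}\label{classical}
Let $m>1$ and let $\tilde A(x,z)$ be a vector field, of class $C^1$ in $z$, such that for some $C\ge1$
\begin{gather*}
\partial\tilde A(x,z)\xi\cdot\xi\ge C^{-1}\br z^{m-2}|\xi|^2,\qquad|\tilde A(x,z)|+\br z|\partial\tilde A(x,z)|\le C\br z^{m-1},\\
|\tilde A(x,z)-\tilde A(y,z)|\le C|x-y|^\nu\br z^{m-1}.
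\end{gather*}
Then every bounded weak solution $w\in W^{1,m}$ of $\diver\tilde A(x,Dw)=0$ has locally H\"older continuous gradient.
\end{lem}

We also recall the fractional Morrey inequality \cite[Theorem 8.2]{DPV}, in its scale invariant form. If $B$ is a ball and $p>2n$, then
\begin{equation}\label{morrey}
[w]_{C^{0,1-2n/p}(B)}^p\le c(n,p)\int_B\int_B\frac{|w(x)-w(y)|^p}{|x-y|^p}\dd x\dd y.
\end{equation}
The size of $A$ is measured by the function
\[
g(x,s)\coloneqq\frac{F(x,se_1)}{1+s},\qquad s\ge0,
\]
which is comparable to $1$ in the setting of Theorem \ref{t1}.

\begin{lem}\label{lemg}
The following properties hold.
\begin{itemize}
\item[(i)] $L^{-1}\le g(x,s)\le L(1+s)^\sigma$ and $(1+s)|\partial_sg|\le(L+1)g$. In particular $g(x,Ks)\le K^{L+1}g(x,s)$ for $K\ge1$.
\item[(ii)] $g(x,s_1)\le cg(x,s_2)$ if $s_1\le s_2$, and $c^{-1}g(x,|z|)\le F(x,z)/\br z\le cg(x,|z|)$.
\item[(iii)] $g(x,s)\le cg(y,s)$ if $s|x-y|\le1$. In case {\rm(B)} this holds for every $s$.
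\end{itemize}
\end{lem}
\begin{proof}
Property (i) follows directly from \eqref{gen}. By convexity, $F(x,s_1e_1)\le L+\frac{1+s_1}{1+s_2}F(x,s_2e_1)$, which gives the first part of (ii). For the second part, integrate $|\partial\log F|\le L/\br z$ along an arc of circle from $z$ to $|z|e_1$. Under the hypotheses of (iii), either \eqref{osc} or (B) gives $F(x,se_1)\le F(y,se_1)+L+cs$, and we conclude because $g\ge1/L$.
\end{proof}

\begin{lem}\label{coco}
If $|z'|\le|z|$, then
\begin{equation}\label{coco1}
|z|^2|A(x,z)-A(x,z')|^2\le cF(x,z)\V(x;z,z').
\end{equation}
In case {\rm(B)} we also have, for all $x,y\in\Omega$,
\begin{equation}\label{coco2}
|z|^2|\partial_xA(y,z)-\partial_xA(y,z')|^2\le cF(x,z)\V(x;z,z').
\end{equation}
\end{lem}
\begin{proof}
We may assume $z\ne0$. Let $G\in C^1(\R^n)\cap C^2(\R^n\setminus\{0\})$ be convex and satisfy $\br\xi|\partial G(\xi)|+|\xi|^2|\partial^2G(\xi)|\le cF(x,\xi)$. Put
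\[
\tilde G(\xi)\coloneqq G(\xi)-G(z')-\partial G(z')\cdot(\xi-z')\ge0,\qquad b\coloneqq\partial\tilde G(z)=\partial G(z)-\partial G(z').
\]
By Lemma \ref{lemg} there is $\Lambda=cF(x,z)/|z|^2$ such that $|b|\le\Lambda|z|/2$ and $|\partial^2G|\le\Lambda$ on $B_{|z|/2}(z)$. Hence $0\le\tilde G(z-b/\Lambda)\le\tilde G(z)-|b|^2/(2\Lambda)$. Since $\tilde G(z)\le b\cdot(z-z')$, we obtain
\begin{equation}\label{coco3}
|z|^2|b|^2\le cF(x,z)\,b\cdot(z-z').
\end{equation}
The choice $G=F(x,\cdot)$ gives \eqref{coco1}. In case (B) we take
\[
G=LF(x,\cdot)+s^{-1}\bigl(F(x+se_j,\cdot)-F(x,\cdot)\bigr)
\]
with $s>0$ small. Then $|\partial G|\le L|A(x,\cdot)|+L$, and \eqref{hess} gives $0\le\partial^2G\le2L\partial^2F(x,\cdot)$. So \eqref{coco3} applies, and $b\cdot(z-z')\le2L\V(x;z,z')$. Letting $s\to0$ and using \eqref{coco1}, we get \eqref{coco2} for $y=x$. By Lemma \ref{lemg} and \eqref{hess}, the right-hand side of \eqref{coco2} changes by at most a constant factor when $x$ varies. This gives the general case.
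\end{proof}

\begin{lem}\label{bounded}
If $F(x,z)\le L\br z^q$ for some $q\in[1,n/(n-1)]$, then every local minimizer $u$ is locally bounded.
\end{lem}
\begin{proof}
This is De Giorgi's argument. Let $u_k\coloneqq(u-k)_+$ and $\chi\in C_c^\infty(\Omega,[0,1])$. By the chain rule in $BV$, $D^su_k=\vartheta D^su$ with $0\le\vartheta\le1$. The function $w\coloneqq u-\chi^2u_k$ thus satisfies $D^sw=(1-\chi^2\vartheta)D^su$. On $\{u>k,\chi>0\}$, convexity and $q\le2$ give
\[
F(x,\nabla w)\le(1-\chi^2)F(x,\nabla u)+c(1+u_k^q|D\chi|^q).
\]
Minimality and Sobolev's inequality then yield
\[
\|\chi^2u_k\|_{L^{n/(n-1)}}\le c\int_{\{u>k,\,\chi>0\}}(1+u_k^q|D\chi|^q)\dd x.
\]
Fix $B_r\Subset\Omega$ and $k\ge1$. Let $k_i\coloneqq(2-2^{-i})k$, $r_i\coloneqq(1+2^{-i})r/2$ and $Y_i\coloneqq\int_{B_{r_i}}u_{k_i}^q\dd x$. We have $|B_{r_i}\cap\{u>k_{i+1}\}|\le2^{(i+1)q}Y_i$. The last display and H\"older's inequality give $Y_{i+1}\le C^{i+1}Y_i^{1+q/n}$, with $C$ independent of $k$. As $Y_0\to0$ for $k\to\infty$, we get $Y_i\to0$ for large $k$, that is, $u\le2k$ in $B_{r/2}$. The lower bound is proved in the same way.
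\end{proof}

\subsubsection{Absence of Lavrentiev gap}
The function $(x,s,z)\mapsto sF(x,z/s)$, extended by $F^\infty$ at $s=0$, is a supremum of continuous functions that are linear in $(s,z)$. Reshetnyak's theorem \cite[Theorem 2.38]{AFP} therefore shows that, for open $U\Subset\Omega$, the functional $\F(\cdot,U)$ is lower semicontinuous under weak* convergence in $BV(U)$. In the opposite direction we have the following lemma, in the spirit of \cite{ELM,BCM,DP}.

\begin{lem}\label{lav}
Let $w\in BV_{\loc}(\Omega)\cap L^\infty_{\loc}(\Omega)$ have locally finite energy, and let $B\Subset\Omega$ be a ball. Then $\limsup_{\varepsilon\to0}\F(w*\varrho_\varepsilon,B)\le\F(w,\overline B)$.
\end{lem}
\begin{proof}
Fix $x\in B$ and let $\xi\coloneqq D(w*\varrho_\varepsilon)(x)$. As $w$ is locally bounded, $|\xi|\le C/\varepsilon$. By \eqref{osc}, $|A(y,s\xi)-A(x,s\xi)|\le C\varepsilon^\nu$ for $y\in B_\varepsilon(x)$ and $s\in[0,1]$. Using the convexity of $F(y,\cdot)$ and the continuity of $F(\cdot,0)$, we obtain
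\[
F(y,z)\ge F(x,\xi)+A(x,\xi)\cdot(z-\xi)-o(1)(1+|\xi|+|z|)
\]
as $\varepsilon\to0$, uniformly in $x,y,z$. In particular $F^\infty(y,z)\ge A(x,\xi)\cdot z-o(1)|z|$. We apply these inequalities to the two parts of $Dw$ and integrate against $\varrho_\varepsilon(x-y)$. The terms containing $A(x,\xi)$ cancel, and we are left with
\[
F(x,\xi)\le(\varrho_\varepsilon*\F(w,\cdot))(x)+o(1)\bigl(1+(\varrho_\varepsilon*|Dw|)(x)\bigr).
\]
It remains to integrate over $B$.
\end{proof}

\section{$L^\infty$-estimate for the regularized problem}\label{apriori}
For $\varepsilon\in(0,1/4)$ we define
\begin{equation}\label{reg}
F_\varepsilon(x,z)\coloneqq(F(x,\cdot)*\varrho_\varepsilon)(z)+\varepsilon(1+|z|^2)^{\frac{1+\sigma}{2}}.
\end{equation}
Then $F_\varepsilon\ge F$ by Jensen's inequality, and $F_\varepsilon\to F$ locally uniformly. Moreover, $F_\varepsilon$ satisfies the assumptions of Section \ref{standing}, with $L$ replaced by a constant $c$ independent of $\varepsilon$. Indeed, $F(x,z+\xi)\le e^LF(x,z)$ for $|\xi|\le1$, and $|\partial^2F_\varepsilon|\le c/\varepsilon$ for $|z|\le2\varepsilon$; these two facts give the upper bounds in \eqref{gen}. The last line of \eqref{gen} and \eqref{hess} hold in the sense of distributions in $z$, so they pass to the convolution, as do the other conditions in (A) and (B). Finally, since $\sigma\ge2-\mu$, the field $\partial F_\varepsilon$ satisfies the hypotheses of Lemma \ref{classical} with $m=1+\sigma$ and $C$ depending on $\varepsilon$. Bounded minimizers of the regularized functionals are therefore of class $C^1$, and the next theorem applies to them uniformly in $\varepsilon$.

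\begin{thm}\label{tapriori}
Let $F$ be as in Section \ref{standing}, let $B_r\Subset\Omega$ with $r\le1$, and let $u\in C^1(\overline{B_r})$ be a weak solution of $\diver A(x,Du)=0$ in $B_r$. Then \eqref{est} holds with $c\equiv c(n,\mu,L)$ and $\theta=1+4/\sigma$.
\end{thm}

\begin{proof}
We may assume that $B_r$ is centered at the origin. We fix
\[
p\coloneqq\max\{48n/\nu,\,2L+4\},\qquad\omega\coloneqq\osc_{B_r}u.
\]
Let $\delta\in(0,1]$ be a number to be chosen in Step 5; until then, no constant $c$ depends on $\delta$. For $s\ge0$ we set
\[
\Phi(s)\coloneqq\delta(e^{s/\delta}-1),\qquad\phi(s)\coloneqq\frac{\Phi(s)}{\Phi'(s)}=\delta(1-e^{-s/\delta}),\qquad\Theta\coloneqq e^{2p\omega/\delta}.
\]
Note that $0<\phi'\le1$. With a pair of distinct points $x,y\in B_r$ we associate
\begin{gather*}
t\coloneqq|x-y|,\qquad v\coloneqq u(x)-u(y),\qquad z_x\coloneqq Du(x),\qquad z_y\coloneqq Du(y),\\
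W\coloneqq\Bigl(\frac{\Phi(|v|)}{t}\Bigr)^p,\qquad\ell\coloneqq\frac{\phi(|v|)}{t}.
\end{gather*}
The purpose of the exponential is to have
\begin{equation}\label{small}
t\ell\le\delta.
\end{equation}
Integrands containing the factor $W$ are set equal to zero where $v=0$. Since $u$ is Lipschitz, $\ell$ is bounded, and so is $W\ell^{-j}=e^{j|v|/\delta}(\Phi(|v|)/t)^{p-j}$ for $0\le j\le p$. Hence all the integrals below are finite and all the test functions are Lipschitz. In Steps 1--5 we estimate
\[
I(R)\coloneqq\int_{B_R}\int_{B_R}W\dd x\dd y.
\]
Let $r/2\le R_1<R_2\le r$, $d\coloneqq(R_2-R_1)/4$ and $0<h\le d/8$. We use the sets
\[
P\coloneqq\{(x,y):y\in B_{R_1},\ t<h\},\qquad S\coloneqq\{(x,y):x,y\in B_{R_1+2d},\ t<2h\}
\]
and the cut-off functions
\begin{gather*}
\zeta(x)\coloneqq\min\{1,(R_1+2d-|x|)_+/d\},\qquad\chi_h(t)\coloneqq\min\{1,(2-t/h)_+\},\\
\eta(x,y)\coloneqq\min\{\zeta(x),\zeta(y)\}\chi_h(t).
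\end{gather*}
Then $\eta=1$ on $P$ and $\eta=0$ outside $S$. With $\bar D\coloneqq D_x+D_y$, we have $|\bar D\eta|\le1/d$ and $t|D_x\eta|\le4$. Moreover,
\begin{equation}\label{etamon}
\eta(x,y)\le\eta(x',y)\qquad\text{for every }x'\text{ on the segment }[y,x].
\end{equation}

\medskip\noindent{\it Step 1: A Caccioppoli inequality.} We set
\[
\G_x\coloneqq\br{z_x}+\frac{F(x,z_x)}{(1+\ell)^{\sigma}},\qquad Q\coloneqq1+\frac{\G_x+\G_y}{\ell}+\frac{\br{z_x}\br{z_y}}{\ell^2},
\]
where $\G_y$ is defined in the same way as $\G_x$, and we prove that
\begin{equation}\label{step1}
\QQ\coloneqq\iint_SWQ\le c\,(I(R_2)+\Theta).
\end{equation}
We first claim that, if $B_{2\tau}(y)\Subset B_r$ and $j\in\{1,2\}$, then
\begin{equation}\label{cacc}
\int_{B_\tau(y)}W\ell^{-j}\G_x\dd x\le c\int_{B_{2\tau}(y)}W\ell^{-j}(1+\ell)\dd x.
\end{equation}
Keeping $y$ fixed, we regard $\Xi\coloneqq W\ell^{-j}/g(y,\ell)$ and $\Gamma\coloneqq t\ell\,\Xi$ as functions of $|v|$ and $t$. By Lemma \ref{lemg}(i) and $p\ge2L+4$,
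\[
\frac{\partial\Gamma}{\partial|v|}=\Bigl[p+\Bigl(1-j-\frac{\ell\,\partial_sg(y,\ell)}{g(y,\ell)}\Bigr)\phi'\Bigr]\Xi\in\Bigl[\frac p2\Xi,\,2p\,\Xi\Bigr],\qquad\Bigl|\frac{\partial\Gamma}{\partial t}\Bigr|\le c\ell\,\Xi.
\]
We test the equation with $x\mapsto\sgn(v)\chi^{L+2}\Gamma$, where $\chi=\chi_\tau(t)$. Since $A(x,z)\cdot z\ge F(x,z)-L$ and $|A(x,z)|\le LF(x,z)/\br z$, we get
\[
\int\chi^{L+2}\,\Xi\,F(x,z_x)\dd x\le c\int_{B_{2\tau}(y)}\Xi\dd x+c_1\int\chi^{L+1}\ell\,\Xi\,\frac{F(x,z_x)}{\br{z_x}}\dd x.
\]
The part of the last integral where $\chi\br{z_x}\ge2c_1\ell$ is absorbed into the left-hand side. On the remaining part $|z_x|\le2c_1\ell/\chi$, so Lemma \ref{lemg} and \eqref{small} give $\chi^{L+1}F(x,z_x)/\br{z_x}\le cg(y,\ell)$. Therefore
\[
\int_{B_\tau(y)}W\ell^{-j}\,\frac{F(x,z_x)}{g(y,\ell)}\dd x\le c\int_{B_{2\tau}(y)}W\ell^{-j}(1+\ell)\dd x.
\]
Considering separately the cases $|z_x|\le\ell$ and $|z_x|>\ell$, we see from Lemma \ref{lemg} that $\G_x\le1+\ell+cF(x,z_x)/g(y,\ell)$. This proves \eqref{cacc}.

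The quantities $W$ and $\ell$ are symmetric in $(x,y)$, so \eqref{cacc} also holds with the two variables exchanged. For the middle term of $Q$ we use it once, with $j=1$. For the last term we use it first in $x$, with $\tau=2h$ and $j=2$, and then in $y$, with $\tau=4h$ and $j=1,2$:
\begin{align*}
\iint_SW\frac{\br{z_x}\br{z_y}}{\ell^2}&\le c\int_{B_{R_1+2d+4h}}\int_{B_{4h}(x)}W(\ell^{-2}+\ell^{-1})\br{z_y}\dd y\dd x\\
&\le c\int_{B_{R_2}}\int_{B_{R_2}}W(1+\ell^{-2})\dd y\dd x.
\end{align*}
Here we used $12h<2d$. As $W\ell^{-2}\le W+W\ell^{-p}\le W+\Theta$, we obtain \eqref{step1}.

\medskip\noindent{\it Step 2: A Hardy-type inequality.} Without using the equation, we prove that
\begin{equation}\label{step2}
\iint_PW\le4p\iint_PW\,\frac{|z_x-z_y|}{\ell}+c\,\Theta h^{-p}.
\end{equation}
Fix $y\in B_{R_1}$ and a unit vector $e$, and let $x=y+te$. On a connected component of $\{t\in(0,h):v\ne0\}$ we consider the functions of $t$
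\[
U\coloneqq t^nW,\qquad\kappa\coloneqq\sgn(v)\frac{z_y\cdot e}{\ell},\qquad\lambda\coloneqq\sgn(v)\frac{(z_x-z_y)\cdot e}{\ell}.
\]
Since $t|v|'=\phi(|v|)(\kappa+\lambda)$, we have
\[
tU'=(p\kappa-p+n+p\lambda)U,\qquad t\kappa'=\kappa\bigl(1-\phi'(|v|)(\kappa+\lambda)\bigr).
\]
Let $\psi\coloneqq\max\{-1,\min\{1,p\kappa-p+n\}\}$. Almost everywhere on the set where $|p\kappa-p+n|\ge1$, we have $\psi'=0$ and so $t(U\psi)'\ge(1-p|\lambda|)U$. On the complementary set $1/2\le\kappa\le1-1/p$, because $n\ge2$ and $p\ge2n+2$. There $tU'\psi\ge-p|\lambda|U$ and
\[
t\psi'=pt\kappa'\ge p\kappa(1-\kappa)-p|\lambda|\ge\tfrac12-p|\lambda|.
\]
In both cases $t(U\psi)'\ge(\frac12-2p|\lambda|)U$. The function $U\psi$ tends to zero at the endpoints of each component, except possibly at $t=h$. Integrating and summing over the components, we find
\[
\int_0^hU\,\frac{{\rm d}t}{t}\le4p\int_0^hU|\lambda|\,\frac{{\rm d}t}{t}+2U(h).
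\]
As $U(h)\le\Theta h^{-p}$, integration in $e$ and $y$ gives \eqref{step2}.

\medskip\noindent{\it Step 3: A chain inequality.} We define
\[
\beta(s)\coloneqq\sgn(s)\Phi(|s|)^p\phi(|s|)^{\mu-1},\qquad\rho\coloneqq t^{2-\mu-p},
\]
and abbreviate $\beta=\beta(v)$, $\beta'=\beta'(v)$. Since $\beta'=\Phi^p\phi^{\mu-2}(p+(\mu-1)\phi')$, we have
\begin{equation}\label{weights}
|\beta|\rho=Wt\ell^{\mu-1},\qquad pW\ell^{\mu-2}\le\beta'\rho\le2pW\ell^{\mu-2}.
\end{equation}
Let $\ds(x,y)\ge0$ be bounded, measurable and symmetric, and let it satisfy the triangle inequality. We prove that
\begin{equation}\label{step3}
\iint\eta|\beta|\rho\,\ds\le c\,\Theta\iint\eta\beta'\rho\,t|z_x|\,\ds.
\end{equation}
Put $N\coloneqq p+\mu-1$. For $0\le s\le\omega$ we have $e^{-\omega/\delta}s\le\phi(s)\le s\le\Phi(s)\le e^{\omega/\delta}s$. Hence $\beta(s)\le e^{p\omega/\delta}s^N$ and $s^{N-1}\le e^{2\omega/\delta}\beta'(s)$. Let $x_\tau\coloneqq y+\tau(x-y)$. Since $u(x_\tau)$ takes all the values between $u(y)$ and $u(x)$,
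\[
|v|^N\le c\int_0^1\min\{|u(x_\tau)-u(y)|,|u(x_\tau)-u(x)|\}^{N-1}\,t|Du(x_\tau)|\dd\tau.
\]
Using $\ds(x,y)\le\ds(x_\tau,y)+\ds(x_\tau,x)$, we deduce
\[
|\beta|\,\ds(x,y)\le c\,\Theta\int_0^1t|Du(x_\tau)|\sum_{\xi\in\{x,y\}}\beta'(u(x_\tau)-u(\xi))\,\ds(x_\tau,\xi)\dd\tau.
\]
We multiply by $\eta\rho$ and integrate in $(x,y)$. By symmetry the two terms of the sum give the same contribution, so we consider only $\xi=y$. For fixed $y$ and $\tau$ we change variables from $x$ to $x'=x_\tau$. Then ${\rm d}x=\tau^{-n}{\rm d}x'$ and $t\rho=\tau^{p+\mu-3}|x'-y|^{3-\mu-p}$. Inequality \eqref{step3} now follows from \eqref{etamon} and $p+\mu-3\ge n$.

\medskip\noindent{\it Step 4: The energy estimate.} We write
\[
(A(x,z_x)-A(y,z_y))\cdot(z_x-z_y)=\V+E\cdot(z_x-z_y),
\]
where the error $E$ is evaluated at the smaller of the two gradients:
\[
\begin{aligned}
&\V\coloneqq\V(x;z_x,z_y),\quad E\coloneqq A(x,z_y)-A(y,z_y)&&\text{if }|z_y|\le|z_x|,\\
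&\V\coloneqq\V(y;z_y,z_x),\quad E\coloneqq A(x,z_x)-A(y,z_x)&&\text{if }|z_y|>|z_x|.
\end{aligned}
\]
In this step we prove that
\begin{equation}\label{step4}
J\coloneqq\iint\eta^2\beta'\rho\,\V\le c\bigl(\delta^{\mu-1}+\Theta^2d^{-2}h^\sigma\bigr)\QQ.
\end{equation}
Let $Z\coloneqq|z_x|+|z_y|$, $m\coloneqq\min\{|z_x|,|z_y|\}$ and $F^*\coloneqq F(x,z_x)+F(y,z_y)$. The definition of $Q$ gives $Z\le\ell Q$, $mZ\le2\ell^2Q$ and $F^*\le\ell(1+\ell)^\sigma Q$. On $S$ we have $t\le1$, so \eqref{small} implies
\begin{equation}\label{pt1}
\ell^{\mu-2}t^{\mu-1}(1+tm)Z\le3\delta^{\mu-1}Q,\qquad\ell^{\mu-2}t^2F^*\le2t^{3-\mu-\sigma}Q=2t^\sigma Q.
\end{equation}
By \eqref{osc}, $|E|\le ct^\nu(1+tm)$. Since $2+\nu-\mu\ge\sigma$, the first inequality in \eqref{pt1} gives
\begin{equation}\label{pt2}
\ell^{\mu-2}tZ|E|\le ct^\sigma Q.
\end{equation}

In case (A) we choose $\ds(x,y)\coloneqq|A(x,z_x)-A(y,z_y)|$. In case (B) we choose
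\[
\ds(x,y)\coloneqq|A(x,z_x)-A(y,z_y)|+\sup_{\xi\in B_r}|\partial_xA(\xi,z_x)-\partial_xA(\xi,z_y)|.
\]
Both functions are admissible in Step 3, and Lemma \ref{coco} shows that $Z\ds\le c(F^*\V)^{1/2}+Z|E|$. By the Cauchy--Schwarz inequality, \eqref{weights}, \eqref{pt1} and \eqref{pt2},
\begin{equation}\label{T}
T\coloneqq\iint\eta\beta'\rho\,tZ\,\ds\le c(Jh^\sigma\QQ)^{1/2}+ch^\sigma\QQ.
\end{equation}

The function $\Psi\coloneqq\eta^2\beta\rho$ is Lipschitz and has compact support in $B_r\times B_r$. The equation gives $\iint A(x,z_x)\cdot D_x\Psi=0$, and the divergence theorem gives $\iint A(x,z_x)\cdot D_y\Psi=0$. The same holds with $x$ and $y$ exchanged. Hence
\[
\iint(A(x,z_x)-A(y,z_y))\cdot\bar D\Psi=0.
\]
As $\bar D\rho=0$, we have $\bar D\Psi=\eta^2\beta'\rho\,(z_x-z_y)+2\eta\beta\rho\,\bar D\eta$. Therefore, by \eqref{step3},
\begin{equation}\label{J}
J\le|J_E|+c\,\Theta d^{-1}T,\qquad\text{where }J_E\coloneqq\iint\eta^2\beta'\rho\,E\cdot(z_x-z_y).
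\end{equation}

In case (A) we have $\nu=\mu-1$, so \eqref{weights} and \eqref{pt1} give $|J_E|\le c\delta^{\mu-1}\QQ$.

In case (B) the first order part of $E$ is too large, and we integrate it by parts. Let $\bb_x\coloneqq\partial_xA(x,z_x)$ and $\bb_y\coloneqq\partial_xA(y,z_y)$, so that
\begin{equation}\label{bxy}
|\bb_x-\bb_y|\le\ds+Lt^{\mu-2}.
\end{equation}
By Taylor's formula, $E$ differs by at most $ct^{\mu-1}$ from one of the vectors $\bb_x(x-y)$ and $\bb_y(x-y)$. By \eqref{bxy}, it differs by at most $c(t\ds+t^{\mu-1})$ from both. We set $X\coloneqq\eta^2\rho\,(x-y)$ and use \eqref{weights} and \eqref{pt1} to get
\[
|J_E|\le|J_0|+cT+c\delta^{\mu-1}\QQ,\qquad J_0\coloneqq\iint\beta'\bigl[(\bb_yX)\cdot z_x-(\bb_xX)\cdot z_y\bigr].
\]
Now $\beta'z_x=D_x\beta$ and $\bb_y$ does not depend on $x$. Likewise $-\beta'z_y=D_y\beta$ and $\bb_x$ does not depend on $y$. Thus
\[
J_0=-\iint\beta\tr(\bb_yD_xX+\bb_xD_yX)=\iint\beta\tr\bigl((\bb_x-\bb_y)D_xX-\bb_x\bar DX\bigr).
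\]
We have $|D_xX|\le c\eta\rho$ and $|\bar DX|\le c\eta\rho t/d$. Moreover, \eqref{small} and \eqref{weights} give $|\beta|\rho t^{\mu-2}\le\delta^{\mu-1}W$ and $|\beta|\rho t\le t^{3-\mu}W\le t^\sigma W$ on $S$. By \eqref{bxy} and \eqref{step3},
\[
|J_0|\le c\iint\eta|\beta|\rho\,\bigl(\ds+t^{\mu-2}+t/d\bigr)\le c\,\Theta T+c(\delta^{\mu-1}+d^{-1}h^\sigma)\QQ.
\]

In both cases \eqref{J} becomes $J\le c(\delta^{\mu-1}+d^{-1}h^\sigma)\QQ+c\,\Theta d^{-1}T$. We insert \eqref{T} and apply Young's inequality to obtain \eqref{step4}.

\medskip\noindent{\it Step 5: The H\"older estimate.} For every $K\ge1$ we have
\begin{equation}\label{three}
\frac{|z_x-z_y|}{\ell}\le\frac1{8p}+cK^\mu\ell^{\mu-2}\V+\frac{2Q}{K}.
\end{equation}
Indeed, suppose that $|z_x-z_y|>\ell/(8p)$. If $1+m\le K\ell$, then \eqref{mon} gives
\[
\V\ge\frac{|z_x-z_y|}{L}\,\frac{\ell}{8p}\,(2K\ell)^{-\mu}.
\]
If $1+m>K\ell$, then $|z_x-z_y|\le2\br{z_x}\br{z_y}/(1+m)\le2\ell Q/K$.

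We insert \eqref{three} into \eqref{step2}, absorb the first term and recall \eqref{weights}. Since $W\le\Theta h^{-p}$ where $t\ge h$, we get
\[
I(R_1)\le\iint_PW+c\,\Theta h^{-p}\le cK^\mu J+cK^{-1}\QQ+c\,\Theta h^{-p}.
\]
By \eqref{step1} and \eqref{step4},
\[
I(R_1)\le c_2\bigl[K^\mu(\delta^{\mu-1}+\Theta^2d^{-2}h^\sigma)+K^{-1}\bigr](I(R_2)+\Theta)+c\,\Theta h^{-p},
\]
with $c_2\equiv c_2(n,\mu,L)\ge1$. We now choose
\[
K\coloneqq4c_2,\qquad\delta^{\mu-1}\coloneqq\frac1{8c_2K^\mu},\qquad h\coloneqq\frac18\bigl(\delta^{\mu-1}d^2\Theta^{-2}\bigr)^{1/\sigma}\le\frac d8.
\]
Then $\delta$ depends only on $n,\mu,L$, and
\[
I(R_1)\le\tfrac12I(R_2)+ce^{c\omega}(R_2-R_1)^{-2p/\sigma}.
\]
Lemma \ref{iter} gives $I(3r/4)\le ce^{c\omega}r^{-2p/\sigma}$. As $\Phi(s)\ge s$, inequality \eqref{morrey} yields
\begin{equation}\label{step5}
H\coloneqq[u]_{C^{0,1-2n/p}(B_{3r/4})}\le ce^{c\omega}r^{-2/\sigma}.
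\end{equation}

\medskip\noindent{\it Step 6: The Lipschitz estimate.} We now take $R_2\le3r/4$ and keep $d$ and $\zeta$ as above. Let $M(R)\coloneqq1+\|Du\|_{L^\infty(B_R)}$ and $M\coloneqq M(R_2)$. For a unit vector $e$ and $0<\tau\le2d$ we define
\[
w_\tau(x)\coloneqq\zeta(x)\bigl(u(x+\tau e)-u(x)\bigr),\qquad G(\tau)\coloneqq\max_{\R^n}w_\tau\ge0,
\]
where $w_\tau$ is extended by zero. Then $|w_\tau|\le M\tau$ and $|Dw_\tau|\le4M$. We claim that
\begin{equation}\label{dyadic}
\frac{G(\tau)}{\tau}\le\frac{G(2\tau)}{2\tau}+\frac{cM^3}{d}\tau^{\nu/4}\qquad\text{for }0<\tau\le d.
\end{equation}
Let $k>0$, $\varphi\coloneqq(w_\tau-k)_+$, $z\coloneqq Du(x+\tau e)$ and $z'\coloneqq Du(x)$. Testing the equation with $\varphi(\cdot-\tau e)-\varphi$, we find
\[
\int_{\{w_\tau>k\}}\bigl(A(x+\tau e,z)-A(x,z')\bigr)\cdot\bigl(\zeta(z-z')+(u(x+\tau e)-u(x))D\zeta\bigr)\dd x=0.
\]
By \eqref{mon}, $\V(x;z,z')\ge c^{-1}M^{-3}|z-z'|^2$. By \eqref{osc}, $|A(x+\tau e,z)-A(x,z)|\le cM\tau^\nu$. By \eqref{gen}, $|A|\le cM$ on the range of $Du$ in $B_{R_2}$. It follows that
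\[
\int_{\{w_\tau>k\}}\zeta|z-z'|^2\dd x\le cM^5d^{-1}\tau^\nu|\{w_\tau>k\}|,
\]
and by H\"older's inequality
\begin{equation}\label{flat}
\int|D\varphi|\dd x\le\Lambda|\{w_\tau>k\}|,\qquad\Lambda\coloneqq cM^3d^{-1}\tau^{\nu/2}.
\end{equation}
On the other hand, for every $x\in\R^n$,
\[
w_\tau(x)+w_\tau(x+\tau e)\le G(2\tau)+M\tau^2/d\eqqcolon2k_0.
\]
So for $k\ge k_0$ the functions $\varphi$ and $\varphi(\cdot+\tau e)$ are never positive at the same point. Setting $Y(k)\coloneqq\int(w_\tau-k)_+\dd x$, we deduce from \eqref{flat} that, for a.e.\ $k\ge k_0$,
\[
2Y(k)=\int|\varphi(x+\tau e)-\varphi(x)|\dd x\le\tau\Lambda|\{w_\tau>k\}|=-\tau\Lambda Y'(k).
\]
Since $Y(k_0)\le cM$, at the level $k_1\coloneqq k_0+(n+1)\tau\Lambda\log(1/\tau)$ we have $Y(k_1)\le cM\tau^{2(n+1)}$. The bound $|Dw_\tau|\le4M$ gives $(G(\tau)-k_1)_+^{n+1}\le cM^nY(k_1)$. Hence $G(\tau)\le k_1+cM\tau^2$, which implies \eqref{dyadic}.

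Let $\tau_0\coloneqq(d/M^3)^{4/\nu}\le d$. We sum \eqref{dyadic} over $\tau=2^{-i}\tau_0$, $i\ge1$. Using \eqref{step5} and $2n/p\le\nu/24$, we obtain
\[
\sup_{B_{R_1}}Du\cdot e\le\frac{G(\tau_0)}{\tau_0}+c\le H\tau_0^{-\nu/24}+c=HM^{1/2}d^{-1/6}+c.
\]
As $e$ is arbitrary, Young's inequality gives
\[
M(R_1)\le\tfrac12M(R_2)+cH^2(R_2-R_1)^{-1/3}+c.
\]
Lemma \ref{iter} and \eqref{step5} now yield \eqref{est}.
\end{proof}

\section{Main Theorems}\label{main}
It remains to transfer Theorem \ref{tapriori} to an arbitrary local minimizer. The functional \eqref{bv} need not be strictly convex on $BV$, so the limit of the regularized solutions must be identified by a separate argument. As in the duality approach of \cite{Bi03}, we use the stress field for this.

\subsection*{Proof of Theorems \ref{t1} and \ref{t2}}
Lemma \ref{bounded} shows that local minimizers are locally bounded in the setting of Theorem \ref{t1}, and it proves the last assertion of Theorem \ref{t2}. So let $u$ be a locally bounded local minimizer, and let $B_r\Subset\Omega$ with $r\le1$. We put $B\coloneqq B_{3r/4}$ and choose a ball $B'$ with $B\Subset B'\Subset B_r$ and $\F(u,\partial B')=0$. The proof has three steps.

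\medskip\noindent{\it Step 1: Approximation.} By Lemma \ref{lav} there are mollifications $u_j\to u$ in $L^1(B')$ such that
\[
\osc_{B'}u_j\le\osc_{B_r}u,\qquad\limsup_{j\to\infty}\F(u_j,B')\le\F(u,B').
\]
With $F_\varepsilon$ as in \eqref{reg}, we choose $\varepsilon_j$ so small that $\int_BF_{\varepsilon_j}(x,Du_j)\dd x\le\F(u_j,B)+1/j$. Let $v_j$ be the minimizer of $w\mapsto\int_BF_{\varepsilon_j}(x,Dw)\dd x$ in $u_j+W_0^{1,1+\sigma}(B)$, extended by $u_j$ to $B'$. Since $F\le F_{\varepsilon_j}$,
\begin{equation}\label{energy}
\limsup_{j\to\infty}\F(v_j,B')\le\F(u,B').
\end{equation}
For $k\ge\sup_Bu_j$, comparison with $\min\{v_j,k\}$ gives $\int_B|D(v_j-k)_+|\dd x\le c|B\cap\{v_j>k\}|$. By Sobolev's inequality, $Y(k)\coloneqq\int_B(v_j-k)_+\dd x$ satisfies $Y\le c(-Y')^{1+1/n}$ and $Y\le c$. Hence $v_j\le\sup_Bu_j+c$ in $B$. In the same way $v_j\ge\inf_Bu_j-c$.

By Lemma \ref{classical}, $v_j\in C^1(B)$. Theorem \ref{tapriori} applies to $F_{\varepsilon_j}$ and $v_j$ on every ball compactly contained in $B$, with constants independent of $j$. By \eqref{energy}, a subsequence of $\{v_j\}$ converges weakly* in $BV(B')$ to a function $v$. This function is bounded, equals $u$ outside $B$, and is locally Lipschitz in $B$. Using balls of radius $r/8$ centered in $B_{r/2}$, we get
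\begin{equation}\label{estv}
\|Dv\|_{L^\infty(B_{r/2})}\le cr^{-\theta}\exp\Bigl(c\osc_{B_r}u\Bigr).
\end{equation}
Lower semicontinuity, \eqref{energy} and the minimality of $u$ give $\F(v,B')=\F(u,B')$.

\medskip\noindent{\it Step 2: $Du=Dv$ in $B$.} The first integral in \eqref{bv} is strictly convex in $\nabla w$, and the second is convex in $D^sw$. Comparing $u$ with $(u+v)/2$, we obtain $\nabla u=\nabla v$ almost everywhere. Thus $D(u-v)=D^su$ in $B$, and we have to show that this measure vanishes.

The function $v$ is also minimizing in $B$, so the locally bounded field $\Sigma\coloneqq A(\cdot,Dv)$ is divergence free there. Let $\chi\in C_c^\infty(B,[0,1])$ and $s\in(0,1)$. In $B$, the derivative of $u-s\chi(u-v)$ is
\[
\bigl(Dv-s(u-v)D\chi\bigr)\dd x+(1-s\chi)D^su.
\]
We use this function as a competitor, divide by $s$ and let $s\to0$. With $\mathsf e\coloneqq{\rm d}D^su/{\rm d}|D^su|$, this gives
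\begin{equation}\label{dual}
\begin{split}
\int\chi F^\infty(x,\mathsf e)\dd|D^su|&\le-\int(u-v)\,\Sigma\cdot D\chi\dd x\\
&=\lim_{\varepsilon\to0}\int\chi\,(\Sigma*\varrho_\varepsilon)\cdot\mathsf e\dd|D^su|.
\end{split}
\end{equation}
Let $|Dv|\le M$ near $\supp\chi$, and set $c_0\coloneqq L^{-1}(2+M)^{-\mu}$. If $|\xi|\le M$ and $|e|=1$, then \eqref{mon} and convexity give
\[
A(x,\xi)\cdot e\le A(x,\xi+e)\cdot e-c_0\le F^\infty(x,e)-c_0.
\]
By \eqref{osc}, it follows that $(\Sigma*\varrho_\varepsilon)(x)\cdot e\le F^\infty(x,e)-c_0/2$ on $\supp\chi$ for small $\varepsilon$. The left-hand side of \eqref{dual} is finite, so $\int\chi\dd|D^su|=0$. Hence $Du=Dv$ in $B$. In particular $u$ is locally Lipschitz, and \eqref{estv} becomes \eqref{est}.

\medskip\noindent{\it Step 3: H\"older continuity of $Du$.} Assume that $\partial^2F$ is continuous on $\Omega\times\R^n$, and let $M>\|Du\|_{L^\infty(B_{r/2})}$. Take $\vartheta\in C_c^\infty(\R^n,[0,1])$ with $\vartheta=1$ on $\{|z|\le2M\}$. Take also a smooth convex function $G$ with bounded Hessian, such that $G=0$ on $\{|z|\le M\}$ and $\partial^2G\ge\mathrm{Id}$ on $\{|z|\ge2M\}$. For large $C$, the field $\tilde A\coloneqq\vartheta A+C\partial G$ satisfies the hypotheses of Lemma \ref{classical} in $B_{r/2}$ with $m=2$, and $\diver\tilde A(x,Du)=0$ there. So $Du$ is locally H\"older continuous.

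Finally, let \eqref{coef} hold with $\alpha<1$. For $B_\tau(x_0)\subset B_{r/4}$, let $\xi$ be the average of $Du$ on $B_\tau(x_0)$, and let $\mathcal E(\tau)\coloneqq\int_{B_\tau(x_0)}|Du-\xi|^2\dd x$. We set
\[
a_0\coloneqq\partial^2F(x_0,\xi),\qquad a(x)\coloneqq\int_0^1\partial^2F(x,\xi+s(Du-\xi))\dd s.
\]
The equation can then be written as
\[
\diver(a_0Du)=\diver\bigl((a_0-a)(Du-\xi)+A(x_0,\xi)-A(x,\xi)\bigr).
\]
Here $\sup_{B_\tau(x_0)}|a-a_0|\to0$ as $\tau\to0$, uniformly in $x_0$. Comparing $u$ with its $a_0$-harmonic replacement, we get
\[
\mathcal E(\tau')\le C\bigl[(\tau'/\tau)^{n+2}+o(1)\bigr]\mathcal E(\tau)+C\tau^{n+2\alpha}\qquad\text{for }\tau'\le\tau.
\]
Campanato's iteration \cite[Chapter III]{Gia} gives $Du\in C^{0,\alpha}_{\loc}(\Omega)$. \qed

\subsection*{Proof of Theorem \ref{t3}}
(i) For $x_1\ne0$, let $\gamma(x_1)>0$ be the solution of $A(x,\gamma e_1)=e_1$. For the two integrands this equation reads, respectively,
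\[
(1+\gamma)^{\mu-1}=1+|x_1|^{-\alpha},\qquad q\gamma^{q-1}(1+\gamma)^{\mu-1}=|x_1|^{-\alpha}.
\]
Hence $\gamma\le C|x_1|^{-\alpha/(\mu-1)}$ in the first case and $\gamma\le|x_1|^{-\alpha/(q+\mu-2)}$ in the second. Under our hypotheses $\gamma\in L^1(-1,1)$, and we define the bounded function
\[
u(x)\coloneqq\sgn(x_1)+\int_0^{x_1}\gamma(s)\dd s.
\]
By convexity, $F(x,z)-z_1\ge F(x,\gamma e_1)-\gamma$ for all $z$. Moreover $F^\infty(x,z)\ge z_1$, with equality when $x_1=0$ and $z=e_1$. The choice $z=0$ shows that $u$ has finite energy. For every competitor $w$ in an open set $U\Subset\Omega$ we obtain
\[
\F(w,U)-D_1w(U)\ge\F(u,U)-D_1u(U).
\]
Since $u-w$ has compact support in $U$, we have $D_1w(U)=D_1u(U)$. So $u$ is a local minimizer.

(ii) The solution of $A(x,\gamma e_1)=(1-\varepsilon^\alpha)e_1$ is
\[
\gamma(x_1)=\Bigl(\frac{1+|x_1|^\alpha}{\varepsilon^\alpha+|x_1|^\alpha}\Bigr)^{1/\alpha}-1\le\frac{2^{1/\alpha}}{\max\{\varepsilon,|x_1|\}}.
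\]
As in (i), $u(x)\coloneqq\int_0^{x_1}\gamma(s)\dd s$ is a local minimizer, and it has the stated properties. \qed

\begin{rem}
Our proof does not cover the corner $\mu=3$, $\alpha=2$. There $\sigma=0$, and the cut-off term in \eqref{step4} is no longer small. For integrands of area type that case is classical \cite{LU,GMS}. We do not know whether \eqref{hess} can be dropped when $\mu>2$. The argument also uses in an essential way that $u$ is scalar.
\end{rem}

\end{document}
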